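\documentclass{amsart}

\usepackage{amssymb,amsmath,esint}
\usepackage[colorlinks,linktocpage]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}{Corollary}
\renewcommand{\themaincor}{\Alph{maincor}}
\theoremstyle{definition}
\newtheorem{problem}[thm]{Problem}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\V}{\mathrm{vol}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\IV}{\mathrm{IV}}
\newcommand{\SV}{\mathrm{SV}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Mx}{\mathcal{M}}
\newcommand{\dr}{\dim_{\mathrm{rect}}}
\DeclareMathOperator{\dv}{div}

\makeatletter
\let\c@equation\c@thm
\makeatother
\numberwithin{equation}{section}

\title[Volume growth and the dimension of asymptotic cones]{A sharp volume bound from the dimension of an asymptotic cone under nonnegative Ricci curvature}
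\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M$ be an open manifold with $\Ric\geq0$. We prove that if $(R_i^{-1}M,p)$ converges to an asymptotic cone of rectifiable dimension $k$, then $\V(B_{R_i}(p))\geq cR_i^k$. There is no hypothesis on the structure of the asymptotic cones or on the volume of unit balls. This settles a problem and a conjecture of Z.~Ye for the rectifiable dimension. It also shows that subquadratic volume growth forces $M$ to split or to have sublinear diameter growth, so that $\pi_1(M)$ is finitely generated. This answers two questions of Navarro, Pan and Zhu.

For the Hausdorff and upper box dimensions, we show that the problem has a negative answer. Given $d>2$ and $\beta>2$, we construct $M$ with $\Ric>0$, noncollapsed unit balls and volume growth of order $d$, whose only asymptotic cone has Hausdorff dimension $\beta$.
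\end{abstract}

\maketitle

\section{Introduction}

Let $M^n$ be an open (complete, connected, noncompact) manifold with $\Ric\geq0$, and write $V(x,r)=\V(B_r(x))$. By classical theorems of Bishop, Calabi and Yau, $V(p,R)$ grows at least linearly and at most like $R^n$. The size of $M$ at infinity is also reflected in its asymptotic cones, the pointed Gromov--Hausdorff limits of $(R_i^{-1}M,p)$ with $R_i\to\infty$. This paper compares the two. Following Ye \cite{Ye}, we put
$$\IV(M)=\liminf_{R\to\infty}\frac{\log V(p,R)}{\log R},\qquad \SV(M)=\limsup_{R\to\infty}\frac{\log V(p,R)}{\log R}.$$

\begin{problem}[{\cite[Problem 1.1]{Ye}}]\label{problem}
Does the order of volume growth bound from above the dimension of some, or of every, asymptotic cone of $M$?
\end{problem}

There are several dimensions to choose from. By Colding--Naber \cite{CN}, for each asymptotic cone $Y$ there is an integer $k$ such that almost every point of $Y$, with respect to a renormalized limit measure, has $\R^k$ as its only tangent cone. This integer does not depend on the measure \cite{Kit}. It is the rectifiable, or essential, dimension $\dr(Y)$. It is related to the Hausdorff and upper box dimensions by
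$$\dr(Y)\leq\dim_H(Y)\leq\dim_{ub}(Y),$$
and Pan--Wei \cite{PW} showed that the first inequality can be strict.

The two extreme growth rates are covered by the work of Cheeger--Colding \cite{CC96,CC} on Euclidean growth and of Sormani \cite{Sor1} on linear growth. In between, the best result we know is the main theorem of \cite{Ye}. It extends a theorem of Tapp for bounded nonnegative sectional curvature.

\begin{thm}[Ye]\label{Ye}
Let $M$ be an open manifold with $\Ric\geq0$, all of whose asymptotic cones are metric cones. Then one of them satisfies $\dim_{ub}(Y)\leq\IV(M)$.
\end{thm}

The proof of Theorem \ref{Ye} relies on the geometry of geodesics in a metric cone. As pointed out in \cite{Ye}, it does not tell at which scales $Y$ appears. Our first result applies to every asymptotic cone of every $M$. It bounds the volume at the scales which produce that cone, with no loss in the exponent.

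\begin{mainthm}\label{main}
Let $M^n$ be an open manifold with $\Ric\geq0$. Suppose that $R_i\to\infty$ and $(R_i^{-1}M,p)\to(Y,y)$, and let $k=\dr(Y)$. Then there is $c>0$, depending only on $n$ and $(Y,y)$, such that for all large $i$,
$$\frac{V(p,R_i)}{R_i^k}\geq c\,\frac{V(p,r)}{r^k}\qquad\text{for all }0<r\leq R_i.$$
In particular, $\liminf_{i\to\infty}R_i^{-k}V(p,R_i)>0$.
\end{mainthm}

The product of $\R^k$ with a flat torus shows that the rate $R_i^k$ is optimal.

\begin{maincor}\label{corA}
Let $M$ be an open manifold with $\Ric\geq0$, and let $s>0$.
\begin{enumerate}
\item Some asymptotic cone satisfies $\dr(Y)\leq\IV(M)$, and every asymptotic cone satisfies $\dr(Y)\leq\SV(M)$.
\item If $\liminf_{R\to\infty}R^{-s}V(p,R)=0$, then some asymptotic cone satisfies $\dr(Y)<s$. If $\lim_{R\to\infty}R^{-s}V(p,R)=0$, then all of them do.
\end{enumerate}
\end{maincor}

Part (2) was conjectured in \cite[Section 1]{Ye} under the additional hypothesis $\inf_xV(x,1)>0$, with the notion of dimension left open.

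Below quadratic growth the three dimensions agree, and Sormani's theorem on linear growth extends to this whole range.

\begin{maincor}\label{corB}
Let $M$ be an open manifold with $\Ric\geq0$.
\begin{enumerate}
\item If $R_i\to\infty$ and $R_i^{-2}V(p,R_i)\to0$, then every subsequential limit of $R_i^{-1}M$, based at $p$, is a line or a half-line.
\item If $V(p,R)=o(R^2)$, then either $M$ is isometric to $\R\times N$ with $N$ compact, or $\mathrm{diam}(\partial B_R(p))=o(R)$ in the distance of $M$. In both cases $\pi_1(M)$ is finitely generated.
\end{enumerate}
\end{maincor}

The Euclidean plane shows that $o(R^2)$ cannot be replaced by $O(R^2)$ in this dichotomy. In \cite{Ye} these conclusions were obtained under a lower bound on the volume of unit balls, or under hypotheses which include uniqueness of the asymptotic cone.

\begin{rem}
Navarro--Pan--Zhu asked in \cite{NPZ1} whether $\SV(M)<2$ implies that $\pi_1(M)$ is finitely generated. In \cite{NPZ2} they introduced
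$$\mathrm{RV}(s)=\limsup_{r\to\infty}V(p,sr)/V(p,r),$$
showed that $\mathrm{RV}(s)=o(s^2)$ implies $V(p,R)=o(R^2)$, and asked whether it implies sublinear diameter growth. Corollary \ref{corB} answers both questions affirmatively, with the necessary exception of $\R\times N$ in the second. So sublinear diameter growth can be dropped from the hypotheses of the two main theorems of \cite{NPZ2}. For instance, $\Ric\geq0$ and $\mathrm{RV}(s)=o(s^2)$ imply that $\pi_1(M)$ is virtually abelian.
\end{rem}

Corollary \ref{corA} removes the hypothesis of Theorem \ref{Ye}, but it bounds a smaller dimension. Our second result shows that this change is unavoidable.

\begin{mainthm}\label{counter}
For all real numbers $d>2$ and $\beta>2$ there is an open manifold $M$, of dimension depending on $d$ and $\beta$, such that
\begin{enumerate}
\item $\Ric>0$ and $\inf_xV(x,1)>0$;
\item $C^{-1}R^d\leq V(p,R)\leq CR^d$ for some $C$ and all $R\geq1$;
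\item $M$ has a unique asymptotic cone $Y$, and $\dim_H(Y)=\beta$.
\end{enumerate}
\end{mainthm}

Thus, for the Hausdorff and upper box dimensions, even the weakest form of Problem \ref{problem} has a negative answer, and the conjecture of \cite{Ye} is false. Without its hypothesis, the conclusion of Theorem \ref{Ye} holds whenever $\IV(M)<2$, by Corollary \ref{corB}, and can fail for each value $\IV(M)>2$. We do not decide whether it holds when $\IV(M)=2$.

Finally, the two statements in Corollary \ref{corA}(1) cannot be merged.

\begin{mainthm}\label{osc}
For every integer $k\geq3$ there is an open manifold with $\Ric>0$ and $\IV(M)=1$ which has an asymptotic cone of rectifiable dimension $k$.
\end{mainthm}

Section 2 contains the main estimate, Theorem \ref{three}: for most $x\in B_R(p)$, the volume $V(x,\sqrt{rR})$ is at least a constant times the geometric mean of $V(p,r)$ and $V(p,R)$. It comes from an entropy monotonicity along Brownian bridges. (Heat kernel methods were recently used in a different way to bound volume growth from above under positive scalar curvature \cite{Ge,KZ}.) In Section 3 we deduce Theorem \ref{main} and its corollaries. Section 4 contains the examples of Theorems \ref{counter} and \ref{osc}.

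\tableofcontents

\section{An inequality between the volumes of three balls}

Integrals are taken with respect to volume unless another measure is shown, and $\fint$ denotes an average. The goal of this section is the following result.

\begin{mainthm}\label{three}
Let $M^n$ be an open manifold with $\Ric\geq0$, let $p\in M$, $0<r\leq R$ and $\delta>0$. If $A\subset B_R(p)$ is a Borel set with $\V(A)\geq\delta V(p,R)$, then
$$\log V(p,r)+\log V(p,R)\leq2\fint_A\log V(q,\sqrt{rR})\,dq+C(n,\delta).$$
\end{mainthm}

The statement is scale invariant, so we take $R=1$ and write $T=r\in(0,1]$. In this section $C$ denotes constants depending only on $n$ and $\delta$; in particular they do not depend on $T$. We write $|x|=d(p,x)$, $B_L=B_L(p)$ and $|A|=\V(A)$, and we let $\mu$ be the normalized volume measure on $A$. The Bishop--Gromov inequality will be used without comment.

The idea is to run a Brownian bridge from $B_T$ to a random point $q\in A$ in time $T$. Proposition \ref{mono} limits how much the position at time $T/2$ can reveal about $q$. Proposition \ref{conc} says that, given $q$, this position is no more uncertain than a random point of $B_{\sqrt T}(q)$. Only the densities of the bridge are needed, and the proof is purely analytic.

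\subsection{The bridge}
Let $H_t(x,y)$ be the heat kernel and $P_t$ the heat semigroup, so that $P_t1=1$. By Li--Yau \cite{LY},
\begin{equation}\label{gauss}
\frac{e^{-d(x,y)^2/3t}}{CV(x,\sqrt t)}\leq H_t(x,y)\leq\frac{Ce^{-d(x,y)^2/5t}}{V(x,\sqrt t)},
\end{equation}
and every positive solution $u$ of the heat equation on $M\times(0,\infty)$ satisfies
\begin{equation}\label{LY}
\Delta\log u\geq-\frac n{2t}.
\end{equation}
By Kotschwar \cite{Kot},
\begin{equation}\label{grad}
|\nabla_x\log H_t(x,y)|\leq C\Big(\frac1{\sqrt t}+\frac{d(x,y)}t\Big).
\end{equation}
Let $a_t=P_t1_{B_T}$. For $q\in A$ and $0\leq t<T$, put
$$b_t^q=\frac{H_{T-t}(\cdot,q)}{a_T(q)},\qquad b_t=\int_Ab^q_t\,d\mu(q),\qquad\sigma^q_t=a_tb^q_t,\qquad\rho_t=a_tb_t.$$
By the semigroup property, $\sigma_t^q$ and $\rho_t=\int_A\sigma_t^q\,d\mu(q)$ are probability densities.

For $t$ in a compact subinterval of $(0,T)$, \eqref{gauss} and \eqref{grad} show that $\log a_t$, $\log b_t$ and $\log b_t^q$ are $O(1+|x|^2)$, that their gradients are $O(1+|x|)$, and that $\sigma_t^q$ and $\rho_t$ have Gaussian decay, uniformly in $q$. Together with Lipschitz cutoff functions, this justifies the differentiations under the integral and the integrations by parts against these densities below.

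\begin{lem}\label{basic}
\begin{enumerate}
\item $\sigma_0^q\leq C/V(p,T)$ for all $q\in A$.
\item $e^{-C(1+|x|^2)/T}\leq a_t(x)\leq1$ for $t\in[T/2,T]$.
\item $|A|\rho_t(x)\leq\min\{2^n,\,Ce^{-|x|^2/C}\}$ for $t\in[T/2,T)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) By \eqref{grad}, $|\nabla\log H_T(\cdot,q)|\leq C/T$ on $B_T$. So $H_T(\cdot,q)$ varies by a bounded factor on $B_T$. Its integral over $B_T$ is $a_T(q)$.

(2) For $y\in B_T$ we have $V(y,\sqrt t)\leq V(p,2)\leq(2/T)^nV(p,T)$. Hence \eqref{gauss} gives $a_t(x)\geq C^{-1}T^ne^{-(1+|x|)^2/T}$, and $T^n\geq e^{-n/T}$.

(3) By \eqref{LY}, the function $w_t=t^{-n}/a_t$ satisfies
$$(\partial_t+\Delta)w=\Big(-\frac nt-2\Delta\log a\Big)w\leq0.$$
Thus $s\mapsto w_{T-s}$ is a positive supersolution of the heat equation. Minimality of the heat kernel gives $P_{T-t}(1_Aw_T)\leq w_t$, that is, $|A|\rho_t\leq(T/t)^n\leq2^n$. If $|x|\geq2$, then $d(x,A)\geq|x|/2$, so (2) and \eqref{gauss} give
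$$|A|\rho_t(x)\leq e^{C/T}\int_AH_{T-t}(x,q)\,dq\leq C\exp\Big(\frac CT-\frac{|x|^2}{40T}\Big).$$
This is at most $Ce^{-|x|^2/80}$ once $|x|$ exceeds a constant. For the remaining $x$ the first bound suffices.
\end{proof}

\subsection{A monotonicity formula}
Let $h(f)=-\int f\log f$ be the entropy of a probability density $f$, and set
$$\mathcal E(t)=h(\rho_t)-2\int_Ah(\sigma_t^q)\,d\mu(q).$$
The derivative of each entropy is a standard computation for entropic interpolations (see \cite{Leo}). The point is that the coefficient $2$ produces a square.

\begin{prop}\label{mono}
For $0<t<T$,
$$\mathcal E'(t)\leq\frac n{T-t}-\int|\nabla\log\rho_t|^2\rho_t.$$
Consequently $\mathcal E(T/2)\leq-\log V(p,T)+C$.
\end{prop}

\begin{proof}
Let $\alpha=\nabla\log a$, $\beta=\nabla\log b$ and $\beta^q=\nabla\log b^q$. Since $\partial_ta=\Delta a$ and $\partial_tb^q=-\Delta b^q$,
\begin{equation}\label{FP}
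\partial_t\sigma^q=\dv\big(\sigma^q(\alpha-\beta^q)\big)=-\Delta\sigma^q+2\dv(\sigma^q\alpha).
\end{equation}
The same holds for $\rho$, with $\beta$ in place of $\beta^q$. As $\nabla\log\sigma^q=\alpha+\beta^q$ and $\nabla\log\rho=\alpha+\beta$, we get
$$\frac d{dt}h(\sigma^q)=\int(|\alpha|^2-|\beta^q|^2)\sigma^q,\qquad\frac d{dt}h(\rho)=\int(|\alpha|^2-|\beta|^2)\rho.$$
By \eqref{LY},
$$\int\langle\alpha+\beta^q,\beta^q\rangle\sigma^q=-\int(\Delta\log b^q)\,\sigma^q\leq\frac n{2(T-t)}.$$
Moreover $\int_A\beta^q\sigma^q\,d\mu(q)=a\nabla b=\beta\rho$. Therefore
\begin{align*}
\mathcal E'&=-\int(|\alpha|^2+|\beta|^2)\rho+2\int_A\int|\beta^q|^2\sigma^q\,d\mu(q)\\
&\leq-\int\big(|\alpha|^2+|\beta|^2+2\langle\alpha,\beta\rangle\big)\rho+\frac n{T-t},
\end{align*}
which is the first claim.

For $t\in[0,T/2]$ the densities have a common Gaussian majorant, and $a_t\to1_{B_T}$ almost everywhere as $t\to0$. So $\mathcal E$ is continuous at $0$, and $\mathcal E(T/2)\leq\mathcal E(0)+n\log2$. Since $\rho_0$ vanishes outside $B_T$, we have $h(\rho_0)\leq\log V(p,T)$. By Lemma \ref{basic}(1), $h(\sigma_0^q)\geq\log V(p,T)-C$. The second claim follows.
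\end{proof}

\subsection{Concentration of the bridge}

\begin{prop}\label{conc}
$\displaystyle\int_Ah(\sigma^q_{T/2})\,d\mu(q)\leq\int_A\log V(q,\sqrt T)\,d\mu(q)+C$.
\end{prop}

Read backwards from time $T$, equation \eqref{FP} describes a diffusion which starts at $q$ and has a drift of size about $1/T$. We must show that this drift does not pull two independent copies of the diffusion apart. We use a logarithmic functional, as in Crippa--De Lellis \cite{CDL}. Following Bru\`e--Semola \cite{BS}, we build it from a Green function rather than from the distance. Part (3) of the next lemma is their maximal estimate; we include a proof of the version we need. Write $\Mx f(x)=\sup_{s>0}\fint_{B_s(x)}|f|$.

\begin{lem}\label{kernel}
There is a smooth, positive, symmetric function $K$ on $M\times M$ with $\int K(x,y)\,dy=1$ such that $\Theta=-\log K$ has the following properties.
\begin{enumerate}
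\item $\Theta(x,x)\leq\log V(x,\sqrt T)+C$.
\item $|\nabla_y\Theta|\leq C/\sqrt T$ and $|\Delta_y\Theta|\leq C/T$.
\item If $X$ is a smooth vector field with $\fint_{B_L}|X|=O(L)$ as $L\to\infty$, then
$$|\langle X(x),\nabla_x\Theta\rangle+\langle X(y),\nabla_y\Theta\rangle|\leq C\big(\Mx|\nabla X|(x)+\Mx|\nabla X|(y)\big).$$
\end{enumerate}
\end{lem}

\begin{proof}
In $N=M\times\R^3$, the volume $V_N((x,\xi),s)$ of a ball is comparable to $s^3V(x,s)$. Integrating \eqref{gauss} for $N$ in time, and then using the Cheng--Yau gradient estimate \cite{CY}, we see that the minimal Green function of $N$ satisfies
\begin{equation}\label{green}
\frac{s^2}{CV_N(z,s)}\leq G(z,w)\leq\frac{Cs^2}{V_N(z,s)},\qquad|\nabla_wG|\leq\frac{CG}s,\qquad s=d(z,w).
\end{equation}
Fix $\xi\in\R^3$ with $|\xi|=\sqrt T$. Put $\bar x=(x,0)$, $\bar y=(y,\xi)$ and
$$K(x,y)=4\pi\sqrt T\,G(\bar x,\bar y)=4\pi\sqrt T\int_0^\infty H_t(x,y)\frac{e^{-T/4t}}{(4\pi t)^{3/2}}\,dt.$$
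This is the Poisson kernel of $M$ at height $\sqrt T$. It is symmetric and has integral $1$. Part (1) and the gradient bound in (2) follow from \eqref{green}. The derivatives $\partial_jG(\bar x,\cdot)$ in the three Euclidean directions are harmonic on $B_{\sqrt T/2}(\bar y)$, and are bounded there by $CG(\bar x,\bar y)/\sqrt T$. The gradient estimate gives $|\partial_j^2G|\leq CG/T$ at $\bar y$. Since $\Delta_yG=-\sum_j\partial_j^2G$, (2) follows.

For (3), lift $X$ to $N$, let $u=G(\bar x,\cdot)$ and $v=G(\bar y,\cdot)$, and consider
$$Z=(Xu)\nabla v+(Xv)\nabla u-\langle\nabla u,\nabla v\rangle X.$$
Away from the poles, the terms of $\dv Z$ containing second derivatives of $u$ and $v$ cancel, so $|\dv Z|\leq C|\nabla X||\nabla u||\nabla v|$. The outward fluxes of $Z$ through small spheres about $\bar x$ and $\bar y$ tend to $-Xv(\bar x)$ and $-Xu(\bar y)$. By \eqref{green}, cutting off at distance $L$ produces an error $O(L^2/V_N(\bar x,L))$, which tends to $0$. Hence
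$$|Xv(\bar x)+Xu(\bar y)|\leq C\int_N|\nabla X||\nabla u||\nabla v|.$$
Let $D=d(\bar x,\bar y)$ and $j\in\mathbb Z$. Consider the points $z$ with $d(\bar x,z)\leq d(\bar y,z)$ and $2^{j-1}D\leq d(\bar x,z)<2^jD$. There $d(\bar y,z)$ is comparable to $\max\{1,2^j\}D$, so
$$|\nabla u|\leq\frac{C2^jD}{V_N(\bar x,2^jD)},\qquad|\nabla v|\leq\frac{C\min\{1,4^{-j}\}D}{V_N(\bar x,D)}.$$
These points contribute at most $C2^{-|j|}G(\bar x,\bar y)\Mx|\nabla X|(x)$ to the integral. Sum over $j$, treat the points closer to $\bar y$ in the same way, and divide by $G(\bar x,\bar y)$.
\end{proof}

We have no uniform unweighted $L^2$ bound for the Hessian of $T\log a_t$. We therefore replace this function by one whose Laplacian is bounded on both sides. The same role is played for Kantorovich potentials by the double obstacle construction of Gigli--Mosconi \cite{GM}, which is also used in \cite{BS}.

\begin{lem}\label{drift}
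Let $t\in[T/2,T)$ and $\Lambda=T/(T-t)$. There are smooth functions $g$ and $w$ on $M$ with $-\log a_t=g/T+w$, such that $\fint_{B_L}|\nabla g|=O(L)$ and
$$\int\Mx|\nabla^2g|\,\rho_t\leq C\sqrt\Lambda,\qquad\int\sqrt T\,|\nabla w|\,\rho_t\leq C\sqrt\Lambda.$$
\end{lem}

\begin{proof}
Put
$$\varphi=-T\log a_t,\qquad\psi=T\log\frac{1+|A|b_t}{2^{n+1}}.$$
By Lemma \ref{basic}, $a_t(1+|A|b_t)<2^{n+1}$, and so $-C\leq\psi<\varphi\leq C(1+|x|^2)$. By \eqref{LY}, $\Delta\varphi\leq n$ and $\Delta\psi\geq-n\Lambda$. Thus $\varphi$ is a supersolution and $\psi$ is a subsolution of the linear equation
$$\Delta g=n\,\frac{g-\psi}{\varphi-\psi}-n\Lambda\,\frac{\varphi-g}{\varphi-\psi}.$$
The coefficient of $g$ on the right is positive. So we can solve the Dirichlet problem with boundary values $\varphi$ on an exhaustion of $M$ by smooth bounded domains, and the solutions lie between $\psi$ and $\varphi$. A subsequence converges to a smooth solution $g$ on $M$, with
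$$\psi\leq g\leq\varphi,\qquad-n\Lambda\leq\Delta g\leq n.$$

Let $L\geq1$. Take a cutoff function $\eta$ which equals $1$ on $B_L$, is supported in $B_{2L}$, and has $|\nabla\eta|\leq2/L$. On $B_{2L}$ we have $|g|\leq CL^2$. Testing $\Delta g\leq n$ against $\eta^2(\sup_{B_{2L}}g-g)$ gives $\fint_{B_L}|\nabla g|^2\leq CL^2$, for every $L\geq1$. Next,
$$\int\eta\,(n-\Delta g)=\int\big(n\eta+\langle\nabla\eta,\nabla g\rangle\big)\leq CV(p,L).$$
Since $n-\Delta g\geq0$, this gives $\fint_{B_L}|\Delta g|\leq C$, and hence $\fint_{B_L}(\Delta g)^2\leq C\Lambda$. The Bochner inequality, integrated against $\eta^2$, yields
$$\int\eta^2|\nabla^2g|^2\leq C\int\big(\eta^2(\Delta g)^2+|\nabla\eta|^2|\nabla g|^2\big)\leq C\Lambda V(p,L).$$
In particular, if $x\in B_L$ and $s\geq L$, the average of $|\nabla^2g|$ over $B_s(x)\subset B_{2s}$ is at most $C\sqrt\Lambda$. For the radii $s\leq L$ we apply the $L^2$ maximal inequality to $1_{B_{2L}}|\nabla^2g|$. Together these give
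\begin{equation}\label{maxL2}
\fint_{B_L}(\Mx|\nabla^2g|)^2\leq C\Lambda.
\end{equation}

Let $w=(\varphi-g)/T$. Then $w\geq0$ and $\Delta w\leq2n\Lambda/T$. From
$$\int\eta^2e^{-w}|\nabla w|^2=\int\eta^2e^{-w}\Delta w+2\int\eta e^{-w}\langle\nabla\eta,\nabla w\rangle$$
we obtain
\begin{equation}\label{errL2}
\fint_{B_L}T|\nabla w|^2e^{-w}\leq C\Lambda.
\end{equation}
Now $|A|\rho_t\leq2^{n+1}e^{-(\varphi-\psi)/T}\leq2^{n+1}e^{-w}$ and $V(p,L)\leq L^n|A|/\delta$. So \eqref{maxL2} and \eqref{errL2} give $\int_{B_L}f^2\rho_t\leq C\Lambda L^n$, both for $f=\Mx|\nabla^2g|$ and for $f=\sqrt T|\nabla w|$. By Lemma \ref{basic}(3), $\int_{M\setminus B_L}\rho_t\leq Ce^{-L^2/C}$. Applying the Cauchy--Schwarz inequality on $B_1$ and on each annulus $B_{2^{j+1}}\setminus B_{2^j}$, and summing, we get $\int f\rho_t\leq C\sqrt\Lambda$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{conc}]
For $t\in[T/2,T)$ put
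$$\Sigma_t(x,y)=\int_A\sigma^q_t(x)\sigma^q_t(y)\,d\mu(q),\qquad J(t)=\iint\Theta\,\Sigma_t.$$
Both marginals of $\Sigma_t$ equal $\rho_t$. Since $K(x,\cdot)$ is a probability density, Jensen's inequality gives $h(\sigma_t^q)\leq\int\Theta(x,y)\sigma^q_t(y)\,dy$ for every $x$. Integrating against $\sigma^q_t(x)\,dx\,d\mu(q)$, we get
$$\int_Ah(\sigma^q_t)\,d\mu(q)\leq J(t).$$

The function $\Theta$ is Lipschitz. Also $\sigma_t^q\leq e^{C/T}H_{T-t}(\cdot,q)$, so $\int d(x,q)\sigma_t^q(x)\,dx\to0$ as $t\to T$, uniformly in $q$. By Lemma \ref{kernel}(1),
$$\lim_{t\to T}J(t)=\int_A\Theta(q,q)\,d\mu(q)\leq\int_A\log V(q,\sqrt T)\,d\mu(q)+C.$$

It remains to bound the variation of $J$. By \eqref{FP},
$$-J'(t)=\iint\big(\Delta_x\Theta+\Delta_y\Theta+2\langle\alpha(x),\nabla_x\Theta\rangle+2\langle\alpha(y),\nabla_y\Theta\rangle\big)\Sigma_t.$$
For fixed $t$, write $\alpha=-\nabla g/T-\nabla w$ as in Lemma \ref{drift}. Lemma \ref{kernel}, with $X=\nabla g$, gives
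$$|J'(t)|\leq\frac CT\Big(1+\int\Mx|\nabla^2g|\,\rho_t+\int\sqrt T\,|\nabla w|\,\rho_t\Big)\leq\frac{C\sqrt\Lambda}T=\frac C{\sqrt{T(T-t)}}.$$
The integral of the right side over $[T/2,T)$ is a constant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{three}]
By Lemma \ref{basic}(3), $h(\rho_{T/2})\geq\log(2^{-n}|A|)\geq\log V(p,1)-C$. Propositions \ref{conc} and \ref{mono} now give
\[\log V(p,1)-2\int_A\log V(q,\sqrt T)\,d\mu(q)-C\leq\mathcal E(T/2)\leq-\log V(p,T)+C.\qedhere\]
\end{proof}

\section{Volume growth and rectifiable dimension}

To apply Theorem \ref{three}, we need a definite proportion of points at which small balls have at most $k$-dimensional volume. Estimates of this kind go back to Cheeger--Colding \cite{CC}. We give a short proof, since it matters that the constants do not depend on the radius $s$.

\begin{lem}\label{typical}
There are $\epsilon=\epsilon(n)>0$ and $C=C(n)$ with the following property. Let $M^n$ be complete with $\Ric\geq0$, and let $1\leq k\leq n$. Suppose that $B_{1/\epsilon}(z)$ is $\epsilon$-close to $B_{1/\epsilon}(0)\subset\R^k$ in the pointed Gromov--Hausdorff sense. Then for every $s\in(0,1]$,
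$$\V\{x\in B_2(z)\mid V(x,s)\leq Cs^kV(z,1)\}\geq C^{-1}V(z,1).$$
\end{lem}

\begin{proof}
By \cite{CC96} (see \cite[Lemma 1.21]{ChN}), there is a harmonic map $u:B_4(z)\to\R^k$ with $|\nabla u|\leq C$ such that $\fint_{B_4(z)}(|\Gamma-I|^2+|\nabla^2u|^2)$ is as small as we wish when $\epsilon$ is small. Here $\Gamma_{ij}=\langle\nabla u_i,\nabla u_j\rangle$. Fix $\epsilon$ so that this average is at most $1$ and $\fint_{B_1(z)}\det\Gamma\geq1/2$.

Let $\eta$ be a cutoff function which equals $1$ on $B_1(z)$, is supported in $B_2(z)$, and has $|\nabla\eta|\leq2$. The measure $m=V(z,1)^{-1}\eta\det\Gamma\,d\V$ has mass at least $1/2$. The vector fields $X_j=\eta\sum_i(\operatorname{adj}\Gamma)_{ji}\nabla u_i$ satisfy
$$X_ju_l=\eta\det\Gamma\,\delta_{jl},\qquad|\dv X_j|\leq C(1+|\nabla^2u|).$$
So for $f\in C_c^\infty(\R^k)$,
$$\Big|\int\partial_jf\,d(u_*m)\Big|=\frac1{V(z,1)}\Big|\int(f\circ u)\dv X_j\Big|\leq C\sup|f|.$$
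Thus $u_*m$ has a compactly supported density of bounded variation, with variation at most $C$. The Sobolev and H\"older inequalities give $u_*m(E)\leq C|E|^{1/k}$ for Borel sets $E\subset\R^k$.

Given $Q>0$, let $F=\{x\in B_2(z)\mid V(x,s)>Qs^kV(z,1)\}$. A maximal $2s$-separated subset of $F$ has at most $3^n/(Qs^k)$ points. So $u(F)$ is covered by that many balls of radius $Cs$, and $m(F)\leq CQ^{-1/k}$. For $Q=Q(n)$ large we get $m(B_2(z)\setminus F)\geq1/4$. Since $\det\Gamma\leq C$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Choose $z\in B_{1/2}(y)$ with tangent cone $\R^k$, and points $z_i\in M$ converging to $z$. There is $s_0\in(0,1/10)$, depending only on $n$ and $(Y,z)$, such that $((s_0R_i)^{-1}M,z_i)$ satisfies the hypothesis of Lemma \ref{typical} for all large $i$. Below, $C$ depends only on $n$ and $s_0$.

If $s_0^2R_i\leq r\leq R_i$, the assertion holds with $c=s_0^{2k}$. If $r<s_0^2R_i$, then $\sqrt{rR_i}<s_0R_i$. Lemma \ref{typical} provides a Borel set $A\subset B_{2s_0R_i}(z_i)\subset B_{R_i}(p)$ with $\V(A)\geq C^{-1}V(p,R_i)$ and
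$$V(q,\sqrt{rR_i})\leq C(r/R_i)^{k/2}V(p,R_i)\qquad\text{for all }q\in A.$$
By Theorem \ref{three}, $V(p,r)V(p,R_i)\leq C(r/R_i)^kV(p,R_i)^2$, as required.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corA}]
For the statements about every cone, apply Theorem \ref{main} to the scales which define the cone. For the statements about some cone, apply it to a convergent subsequence of scales which realize the lower limit.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corB}]
(1) By Theorem \ref{main}, each limit has rectifiable dimension $1$. By Kitabeppu--Lakzian \cite{KL}, a Ricci limit space of rectifiable dimension $1$ is isometric to a line, a half-line, a circle or an interval. Asymptotic cones are noncompact.

(2) By (1), every asymptotic cone is a line or a half-line. We finish with the rescaling argument of \cite[Section 3]{Ye}. If every cone is $([0,\infty),0)$, then $\mathrm{diam}(\partial B_R(p))=o(R)$, and $\pi_1(M)$ is finitely generated by Sormani \cite{Sor2}.

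Otherwise, the base point of some cone $\lim(R_i^{-1}M,p)$ is the midpoint of a segment. Join approximations of its endpoints by minimal geodesics $\gamma_i$ in $M$. Then $d_i=d(p,\gamma_i)=o(R_i)$. If $d_i\to\infty$ along a subsequence, then a limit of $(d_i^{-1}M,p)$ contains a line at distance $1$ from the base point. This is impossible in a line or a half-line. So $d_i$ is bounded and $M$ contains a line. By the Cheeger--Gromoll theorem, $M=\R\times N$. The factor $N$ is compact, since otherwise the asymptotic cones would contain a half-plane.
\end{proof}

\section{Large Hausdorff dimension and oscillating growth}

\subsection{Slow volume growth with large Hausdorff dimension}
In this subsection we prove Theorem \ref{counter}. The asymptotic cone will be a self-similar sector whose two sides carry a singularity of Grushin type. That such a singularity raises the Hausdorff dimension of a Ricci limit space was discovered by Pan--Wei \cite{PW}; see also \cite{DHPW}. It requires a weight which vanishes to high order along the singular set. We confine this vanishing to a thin layer along the sides, where it does not affect the order of volume growth.

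Put $\epsilon=d-2$ and $a=1-1/\beta\in(1/2,1)$. Let $S=\R\times(-1,1)$, with coordinates $(\tau,\theta)$, and let $\zeta=1-\theta^2$. For $0<s\leq1$ set
$$h_s=\log\Big(1+\frac s\zeta\Big),\qquad q_s=\frac{2s}{\zeta(\zeta+s)}.$$
Then $q_s$ increases with $s$. With primes denoting $\theta$-derivatives,
\begin{equation}\label{hs}
h_s'=\theta q_s,\qquad(\zeta+2\theta^2)\frac{q_s}\zeta\leq h_s''\leq\frac{4q_s}\zeta,\qquad s\leq q_s\leq\min\Big\{\frac2\zeta,\frac{2s}{\zeta^2}\Big\}.
\end{equation}
Let $N=64$ and $b=\max\{2\epsilon,16N/(1-a)\}$. Choose first $\delta\in(0,1/2]$ and then $\lambda>0$ so that
$$8N\sqrt{2b\delta}\leq\epsilon(1-a),\qquad\epsilon\lambda^2\leq(1-a)\delta/4.$$
Put $\kappa=\epsilon\lambda^2/(2N)$ and $\eta=\epsilon\lambda^2\delta^3/(16N)$; both are at most $\delta$. Define
$$\omega=\frac{\kappa\theta^2}2+ah_\eta,\qquad U=bh_\delta,\qquad g=e^{2(\lambda\tau+\omega)}(d\tau^2+d\theta^2),\qquad W=\epsilon\lambda\tau-U.$$
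The Gauss curvature $K$ of $g$ is negative, and $|K|g=\omega''(d\tau^2+d\theta^2)$.

\begin{lem}\label{concave}
On $(S,g)$ we have $-\nabla^2W\geq32|K|g$, and $-\nabla^2W\geq c_0\,dW\otimes dW$ for some $c_0>0$.
\end{lem}

\begin{proof}
The formula for the Hessian under a conformal change gives
$$-\nabla^2W=P\,d\tau^2+2Z\,d\tau\,d\theta+Q\,d\theta^2,$$
where
$$P=\epsilon\lambda^2+\omega'U',\qquad Q=U''-\omega'U'-\epsilon\lambda^2,\qquad Z=\lambda(\epsilon\omega'-U').$$
Put $X=b\theta^2q_\delta$, so that $\omega'U'=(\kappa+aq_\eta)X$. By \eqref{hs},
\begin{equation}\label{Q}
Q\geq\frac{bq_\delta}\zeta\big(\zeta+2(1-a)\theta^2-\kappa\big)-\epsilon\lambda^2\geq\frac{(1-a)b}2\,\frac{q_\delta}\zeta.
\end{equation}
Since $\omega''\leq\kappa+4q_\eta/\zeta\leq5q_\delta/\zeta$, it follows that $Q\geq N\omega''$.

We also have $P\geq N\omega''$. Indeed, $N\kappa=\epsilon\lambda^2/2$. If $\zeta\geq\delta$, then $4Nq_\eta/\zeta\leq8N\eta/\delta^3=\epsilon\lambda^2/2$. If $\zeta\leq\delta$, then $\theta^2\geq1/2$ and $q_\delta\geq1/\zeta$, so $aq_\eta X\geq bq_\eta/(4\zeta)\geq4Nq_\eta/\zeta$.

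Next, $\omega'$ and $U'$ have the same sign, and $\epsilon|\omega'|\leq2\epsilon|\theta|q_\delta\leq|U'|$. So $Z^2\leq\lambda^2U'^2=\lambda^2bq_\delta X$. Using $P\geq\kappa(1+X)\geq2\kappa\sqrt X$, \eqref{Q} and $\zeta^2X\leq2b\delta$, we get
$$\frac{Z^2}{PQ}\leq\frac{2N\zeta\sqrt X}{\epsilon(1-a)}\leq\frac{2N\sqrt{2b\delta}}{\epsilon(1-a)}\leq\frac14.$$
Hence $-\nabla^2W\geq\frac12(P\,d\tau^2+Q\,d\theta^2)$, which gives the first claim. The second follows from $(\epsilon\lambda)^2\leq\epsilon P$ and $U'^2\leq2b^2q_\delta/\zeta\leq4bQ/(1-a)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{counter}]
\emph{Step 1: construction of $M$.} Fix an integer $m\geq\max\{2,8\epsilon,4/c_0\}$. For a large number $W_0>0$, put
$$D=\{W\geq W_0\},\qquad F=e^{2(W-W_0)/m}.$$
Let $d_D$ be the distance to $D$ in $(S,g)$, and let $D_2=\{d_D<2\}$.

On $D$ we have $\epsilon\lambda\tau\geq W_0+U$. So $\lambda\tau\geq W_0/\epsilon$ and, as $b\geq2\epsilon$,
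$$\varrho:=\zeta e^{\lambda\tau+\omega}\geq\delta e^{\lambda\tau/2}.$$
Consider the coordinate disc of radius $\zeta(z)/4$ about $z\in S$. On it, for $j\geq1$, the $j$-th derivatives of $\lambda\tau+\omega$ and of $W$ are $O(\zeta(z)^{-j})$. So $\varrho(z)^{-2}g$ has uniformly bounded geometry there, and $|\nabla W|\leq C/\varrho(z)$. We may therefore fix $W_0$ so large that the balls $B_{10}(z)$, $z\in D$, are relatively compact and strongly convex, and that $\tau\geq0$ and $|\nabla W|\leq\frac14e^{-\lambda\tau/4}$ on $D_2$. Since $F\leq e^{\lambda\tau/4}$ on $D_2$ and $F\geq1$ on $D$,
\begin{equation}\label{F}
|\nabla F|\leq1/4,\qquad F\geq1/2\qquad\text{on }D_2.
\end{equation}
The set $D$ has smooth boundary, and it meets each of these balls in a convex set because $W$ is concave. As $K<0$, the function $d_D$ is smooth and convex on $D_2\setminus D$.

Take a smooth convex function $\phi$ with $\phi=0$ on $(-\infty,1/4]$, $\phi(1)=1$ and $\phi'\leq2$. Let $G=F-\phi(d_D)$ on $D_2$. By Lemma \ref{concave},
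\begin{equation}\label{hessG}
-\nabla^2G\geq-\nabla^2F=\frac{2F}m\Big(-\nabla^2W-\frac2m\,dW\otimes dW\Big)\geq\frac{32F}m|K|g.
\end{equation}
We define
$$M=\{(z,v)\in D_2\times\R^{m+1}\mid|v|^2=G(z)\},$$
with the metric induced by the product. Let $\pi:M\to S$ be the projection.

Suppose that $z\notin D$ and $G(z)\geq0$. Then $d_D(z)<1$. Along the segment from $z$ to its nearest point in $D$, the concave function $G$ has positive derivative at the end, and hence throughout. So $\nabla G(z)\neq0$, and $M$ is a smooth hypersurface. Along this segment $\sqrt G$ increases to $1$. Therefore
\begin{equation}\label{collar}
\text{every point of $M$ is within distance $2$ of $\pi^{-1}(D)$.}
\end{equation}
In particular $M$ is connected. The function $e^{\lambda\tau}/\lambda$ is $1$-Lipschitz, proper and unbounded on $M$. So $M$ is complete and noncompact.

\emph{Step 2: curvature and unit balls.} Let $L=(4G+|\nabla G|^2)^{1/2}$. By \eqref{F}, $L^2\leq4F+6\leq16F$. The second fundamental form of $M$ is the restriction of
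$$\mathrm{II}=L^{-1}(2|dv|^2-\nabla^2G).$$
It is positive definite, and $2/L$ is a principal curvature of multiplicity at least $m$. Hence
$$(\operatorname{tr}\mathrm{II})\,\mathrm{II}-\mathrm{II}^2\geq\frac{2(m-1)}L\,\mathrm{II}\geq\frac mL\,\mathrm{II}.$$
Let $e=(e_S,e_v)$ be a nonzero tangent vector of $M$. In the Gauss equation for $\Ric(e,e)$, the ambient curvature contributes at least $-|K||e_S|^2$. By \eqref{hessG},
$$\Ric(e,e)\geq-|K||e_S|^2+\frac m{L^2}\big(2|e_v|^2-\nabla^2G(e_S,e_S)\big)\geq|K||e_S|^2+\frac{2m}{L^2}|e_v|^2>0.$$

Over $\{d_D\leq1/4\}$ the metric of $M$ is $g+df^2+f^2ds_m^2$, where $f=\sqrt F$ and $ds_m^2$ is the round metric of $S^m$. There $f\geq1/2$ and $|\nabla f|\leq1/4$. So a unit ball centered over $z\in D$ contains the product of $B_{1/4}(z)$ with a cap of angular radius $1/(4f(z))$ in $S^m$. The volume of this set has a positive lower bound independent of $z$. Now \eqref{collar} and the Bishop--Gromov inequality complete the proof of (1).

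\emph{Step 3: the asymptotic cone.} Let $Y$ be the metric completion of $(S,g)$. Since $e^\omega$ is comparable to $\zeta^{-a}$ and $a<1$, the segment $\{\tau\}\times(-1,1)$ has length $Ce^{\lambda\tau}$. Thus $Y$ consists of $S$, two sides $\{\theta=\pm1\}$, and one point $o$ at $\tau=-\infty$.

Given $\tau_0$ and $\sigma>0$, there is a compact set $S'\subset S$ with the following property: each point of $S$ with $\tau\leq\tau_0$ can be joined to $S'$ by a path of length at most $\sigma$ along which $W$ does not decrease. To find the path, decrease $|\theta|$; if $\tau$ is very negative, go all the way to $\theta=0$ and then increase $\tau$. In particular $Y$ is proper.

The translation $\Phi_R(\tau,\theta)=(\tau+\lambda^{-1}\log R,\theta)$ multiplies distances by $R$ and adds $\epsilon\log R$ to $W$. So $\pi_R=\Phi_R^{-1}\circ\pi:R^{-1}M\to Y$ is $1$-Lipschitz, and $\pi_R(p)\to o$ as $R\to\infty$. If $S'\subset S$ is compact and $R$ is large, then $\Phi_R(S')\subset D$. On $\pi_R^{-1}(S')=S'\times S^m$ the metric of $R^{-1}M$ is then
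\begin{equation}\label{rescaled}
g+R^{2\epsilon/m-2}(df^2+f^2ds_m^2),
\end{equation}
which collapses to $g$. Lifting almost minimizing curves of $S$, we see that the distortion of $\pi_R$ on $\pi_R^{-1}(S')$ tends to $0$. The paths of the previous paragraph stay in $\Phi_R^{-1}(D)$ if they start there, and then they have lifts which are at most twice as long. By \eqref{collar}, every point of $R^{-1}M$ over $\{\tau\leq\tau_0-1\}$ is thus within $2\sigma+2/R$ of $\pi_R^{-1}(S')$ for large $R$, where $S'$ is the set chosen there. Hence $(R^{-1}M,p)\to(Y,o)$ as $R\to\infty$.

Near a point of a side, $g$ is bi-Lipschitz to $x^{-2a}(d\tau^2+dx^2)$, where $x=1-|\theta|$. In this model, a curve of Euclidean length $\ell$ which starts on $\{x=0\}$ has length at least $\int_0^\ell s^{-a}ds$. Conversely, two points of $\{x=0\}$ at Euclidean distance $\ell$ are joined by three sides of a square, of total length $C\ell^{1-a}$. So the distance on each side of $Y$ is locally comparable to $|\tau-\tau'|^{1-a}$. The sides therefore have Hausdorff dimension $1/(1-a)=\beta>2$, which proves (3).

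\emph{Step 4: volume growth.} Fix a closed disc $S'\subset S$. By \eqref{rescaled}, the volume of $\pi_R^{-1}(S')$ in $M$ is comparable to $R^{2+\epsilon}=R^d$ for large $R$. This set lies in $B_{CR}(p)$ and contains a ball of radius $R/C$. So (2) follows from the Bishop--Gromov inequality.
\end{proof}

\subsection{Oscillating volume growth}
We use a doubly warped product whose behavior changes along a sparse sequence of scales. Oscillating warped products also appear in \cite{PY} and \cite[Section 4]{Ye}.

\begin{proof}[Proof of Theorem \ref{osc}]
Let $l=k-1\geq2$ and $m=13l$. Put $h_1=100$ and $h_{j+1}=e^{h_j}$. Choose a smooth nonincreasing function $Q:[0,\infty)\to(0,1]$ such that $Q=1$ near $0$, $Q(s)\leq2/(1+s^2)$ everywhere, and $Q=h_j^{-2}$ on $[2h_{j-1},h_j]$ for $j\geq2$. For a small $c>0$, define $h(t)$ and $f(t)$ by
$$h(0)=0,\qquad h'=\frac{Q(h)}{\sqrt{1+h^2}},\qquad f=c(1+h^2)^2.$$
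Then $dt^2+h^2ds_m^2+f^2ds_l^2$ is a smooth complete metric on $M=\R^{m+1}\times S^l$. With $w=h'^2/(1+h^2)>0$, direct differentiation gives
$$-\frac{h''}h\geq w,\qquad\frac{1-h'^2}{h^2}\geq w,\qquad\frac{f'h'}{fh}=4w,$$
$$\frac{f''}f\leq12w,\qquad\frac{1-f'^2}{f^2}\geq\Big(\frac1{4c^2}-16\Big)w.$$
The Ricci curvatures in the directions of $\partial_t$, $S^m$ and $S^l$ are, respectively,
\begin{gather*}
-m\frac{h''}h-l\frac{f''}f\geq(m-12l)w,\\
-\frac{h''}h+(m-1)\frac{1-h'^2}{h^2}-l\frac{f'h'}{fh}\geq(m-4l)w,\\
-\frac{f''}f+(l-1)\frac{1-f'^2}{f^2}-m\frac{f'h'}{fh}\geq\Big((l-1)\Big(\frac1{4c^2}-16\Big)-12-4m\Big)w.
\end{gather*}
All three are positive when $c$ is small.

Take $p\in\{t=0\}$. The function $h$ needs time at least $h_j^2$ to cross $[2h_{j-1},3h_{j-1}]$. So $h\leq3\log h_j$ on $[0,h_j^2]$, and
$$V(p,h_j^2)\leq Ch_j^2(\log h_j)^{m+4l}.$$
Since volume growth is at least linear, $\IV(M)=1$.

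Now let $R_j=h_j^4$. As long as $h\leq h_j$, we have $t=h_j^2h^2/2+o(R_j)$ uniformly. So at $t=sR_j$ we get $h/R_j\to0$ and $f/R_j\to4cs^2$, locally uniformly in $s\in(0,1/2)$. Any limit of $(R_j^{-1}M,p)$ therefore contains an open set locally isometric to the $k$-manifold $\big((0,1/2)\times S^l,\ ds^2+(4cs^2)^2ds_l^2\big)$. Its rectifiable dimension is $k$.
\end{proof}

\end{document}
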